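\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\ch}{\mathcal H}
\newcommand{\cp}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cw}{\mathcal W}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\vol}{vol}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}

\title{Simultaneous Approximation with Prime Denominators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

For $y\in\R^d$ we write $|y|$ for the supremum norm and $\|y\|$ for the distance, in this norm, between $y$ and $\Z^d$. Fix $\alpha,\beta\in\R^d$. This paper concerns the exponents $\tau$ for which the inequality
\begin{equation}\label{ineq}
\|p\alpha-\beta\|\leq p^{-\tau}
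\end{equation}
holds for infinitely many primes $p$. The case $d=1$ has a long history. For irrational $\alpha$, Vinogradov, \cite{vinogradov}, obtained every $\tau<\frac15$ and Vaughan, \cite{vaughan}, every $\tau<\frac14$. Sieve methods brought further progress, and for $\beta=0$ Matom\"aki, \cite{mat}, reached every $\tau<\frac13$.

When $d\geq2$ some Diophantine condition on $\alpha$ is needed. The classical case is that in which $\alpha_1,\ldots,\alpha_d$ are algebraic and $1,\alpha_1,\ldots,\alpha_d$ are linearly independent over $\Q$. If $p$ may be any positive integer then, by the work of Schmidt, \cite{schmidt}, the critical exponent for $\beta=0$ is $\frac1d$. One expects the same for primes. Balog and Friedlander, \cite{bf}, obtained a positive exponent for primes, and Harman, \cite{harman}, improved it to roughly $\frac{1}{2d^2}$. As far as we know, no exponent of larger order than $d^{-2}$ has been established. We will show that every $\tau<\frac1{5d}$ is admissible. This determines the order of magnitude of the critical exponent, although a factor of $5$ separates our result from the expected value.

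The difficulty is the following. To detect a box of side $H^{-1}$ one must estimate about $H^d$ exponential sums over the primes up to $x$, with frequencies $h\cdot\alpha$ for $|h|\leq H$. Schmidt's theorem does not prevent such a frequency from lying within $x^{-1}$ of a fraction with denominator about $x^{1/d}$. In that case Vinogradov's bound saves only about $x^{1/(2d)}$. If this saving has to exceed $H^d$ then the exponent is limited to about $\frac1{2d^2}$.

Exponents of order $\frac1d$ are known in two related problems. Maynard, \cite{maynard}, obtained one for the simultaneous small fractional parts, at integer arguments, of $d$ polynomials without constant term. Green's theorem, \cite{green}, on sets with no difference of the form $p-1$ gives one, by the pigeonhole principle, for $\|(p-1)\alpha\|$, with a very small constant. These are recurrence theorems. They hold for all $\alpha$, but they give neither equidistribution nor solutions of (\ref{ineq}) with $\beta=0$.

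Our results all follow from an asymptotic formula which needs information about $\alpha$ at one scale only. Fix $d\in\N$ and $\delta\in(0,\frac1{10})$. Let $x$ be large, let $H\geq x^\delta$, and suppose that $\alpha\in\R^d$ satisfies
\begin{equation}\label{hyp}
\|h\cdot\alpha\|\geq x^{-\frac35+\delta}\quad\text{for all }h\in\Z^d\text{ with }0<|h|\leq H^{3+\delta}.
\end{equation}
By a box we mean a product of $d$ arcs in $(\R/\Z)^d$.

\begin{thm}\label{mainthm}
Under these assumptions, every box $B$ whose sides all have length at least $H^{-1+\delta}$ satisfies
$$\sum_{\substack{p\leq x\\ p\alpha\in B}}\log p=\vol(B)\left(\sum_{p\leq x}\log p+O\bigl(x^{1-\delta^2/11}\bigr)\right).$$
The implied constant depends only on $d$ and $\delta$.
\end{thm}

The main ingredient is Theorem \ref{many}, which bounds the number of $h$ for which $h\cdot\alpha$ is close to a fraction with small denominator. The exponents in this bound do not depend on $d$. It rests on an idea of Maynard, \cite{maynard}: sums of fractions with unrelated denominators take many values, whereas sums of the corresponding vectors $h$ are confined to a small box. Maynard uses this to find many relations with a common denominator and so pass to a problem of lower dimension. We instead bound the number of relations with a common denominator using (\ref{hyp}), and feed that bound into a recursive inequality which controls all denominators together.

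For algebraic numbers we deduce the following.

\begin{thm}\label{algebraic}
Let $\alpha_1,\ldots,\alpha_d$ be real algebraic numbers with $1,\alpha_1,\ldots,\alpha_d$ linearly independent over $\Q$, and let $0<\tau<\frac1{5d}$. Then, as $x\to\infty$,
$$\sum_{\substack{p\leq x\\ p\alpha\in B}}\log p=(1+o(1))\vol(B)x$$
uniformly for boxes $B$ with all sides at least $x^{-\tau}$. In particular, (\ref{ineq}) has infinitely many prime solutions for every $\beta\in\R^d$.
\end{thm}

Thus the primes are equidistributed in cubes of volume $x^{-1/5+\epsilon}$, whatever the dimension. The problem of Balog and Friedlander also allows linear relations. Call $\alpha_1,\ldots,\alpha_s$ \emph{compatible} if every integer linear combination of them which is rational is an integer. This is necessary if all the $\|p\alpha_j\|$ are to be small for a large prime $p$.

\begin{thm}\label{compatible}
Let $\alpha_1,\ldots,\alpha_s$ be compatible real algebraic numbers, and suppose that $1,\alpha_1,\ldots,\alpha_s$ span a space of dimension $d+1\geq2$ over $\Q$. If $\tau<\frac1{5d}$ then infinitely many primes satisfy
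$$\max_{j\leq s}\|p\alpha_j\|\leq p^{-\tau}.$$
\end{thm}

Finally we consider arbitrary vectors. Let $\hat\omega(\alpha)$ be the supremum of those $w$ such that, for every large $T$, some $h\in\Z^d$ has $0<|h|\leq T$ and $\|h\cdot\alpha\|\leq T^{-w}$. Dirichlet's theorem gives $\hat\omega(\alpha)\geq d$. Bugeaud and Laurent, \cite{bl}, proved that for almost all $\beta$ the critical exponent for integer solutions of (\ref{ineq}) is $1/\hat\omega(\alpha)$. Restricting to primes costs at most a factor of $5$.

\begin{thm}\label{general}
Let $\alpha\in\R^d$ with $\hat\omega(\alpha)<\infty$. If $\tau<\frac1{5\hat\omega(\alpha)}$ then (\ref{ineq}) has infinitely many prime solutions for every $\beta\in\R^d$.
\end{thm}

\section{Notation and Standard Results}

As usual $e(y)=e^{2\pi iy}$, $\Lambda$ is the von Mangoldt function, and $m\sim M$ stands for $M<m\leq2M$. The denominator of a rational $\theta$ in lowest terms is $\den\theta$. A bound containing $\epsilon$ is asserted for every $\epsilon>0$. Implied constants may depend on $d$, $\delta$ and $\epsilon$, and $x$ is taken to be large in terms of these. We use the divisor bound without comment.

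Until the end of Section \ref{proofmain} the hypotheses of Theorem \ref{mainthm} are in force. We put
$$\ch=\{h\in\Z^d:0<|h|\leq H\}$$
and
$$X=x^{\frac35-\delta},\quad T=H^{3+\delta},\quad L=\frac TH,\quad \Delta=H^d,\quad \kappa=\frac1{3+\delta}.$$
Thus $\frac14<\kappa<\frac13$, $H=T^\kappa$ and $L^\kappa=H^{1-\kappa}$. By (\ref{hyp}) the points $h\cdot\alpha$ with $h\in[0,T]^d\cap\Z^d$ are at least $X^{-1}$ apart modulo $1$, so $T^d\leq X$. Hence $\Delta\leq X^{1/3}$ and $LX\leq X^{2-\kappa}$. Since $2-\kappa\leq\frac53+\frac\delta9$, we obtain
\begin{equation}\label{sizes}
\#\ch\ll\Delta\leq x^{\frac15-\frac\delta3}\qquad\text{and}\qquad LX\leq x.
\end{equation}

If $(a,q)=1$, $|\xi-a/q|\leq q^{-2}$ and $1\leq M\leq x$ then, by \cite[Chapter 25]{davenport},
\begin{equation}\label{minsum}
\sum_{m\leq M}\min\left(\frac xm,\frac1{\|m\xi\|}\right)\ll\left(\frac xq+M+q\right)\log(2qx).
\end{equation}

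We also need three facts from the geometry of numbers. Let $K\subseteq\R^3$ be a symmetric convex body with successive minima $\lambda_1\leq\lambda_2\leq\lambda_3$ with respect to $\Z^3$, and let $\lambda_1^*$ be the first minimum of its polar body. Then
\begin{equation}\label{geom}
\lambda_1\lambda_2\lambda_3\vol(K)\gg1,\qquad\lambda_3\lambda_1^*\ll1,\qquad\#(K\cap\Z^3)\ll\prod_{i=1}^3\left(1+\frac1{\lambda_i}\right).
\end{equation}
The first two are due to Minkowski and Mahler, see \cite[Chapter VIII]{cassels}. For the third see \cite{bhw}.

\section{Reduction to Exponential Sums}

Our goal is the following estimate.

\begin{thm}\label{expsum}
We have
$$\sum_{h\in\ch}\left|\sum_{n\leq x}\Lambda(n)e(nh\cdot\alpha)\right|\ll x^{1-\delta^2/11}.$$
\end{thm}

\begin{lem}\label{reduction}
Theorem \ref{expsum} implies Theorem \ref{mainthm}.
\end{lem}
\begin{proof}
Write $B=I_1\times\cdots\times I_d$, and let $\chi_j$ be the indicator function of $I_j$. Selberg's construction, \cite[Chapter 1]{montgomery}, gives trigonometric polynomials $f_j^-\leq\chi_j\leq f_j^+$ of degree at most $H$ with
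$$\int_0^1|f_j^\pm(y)-\chi_j(y)|\,dy\leq H^{-1}\leq H^{-\delta}|I_j|.$$
Define
$$F^+(y)=\prod_jf_j^+(y_j),\qquad F^-(y)=F^+(y)-\sum_j\bigl(f_j^+(y_j)-f_j^-(y_j)\bigr)\prod_{i\neq j}f_i^+(y_i).$$
Replacing the factors $f_j^+$ by $\chi_j$ one at a time shows that $F^-\leq\mathbf 1_B\leq F^+$. Both functions have their frequencies in $\ch\cup\{0\}$. Their Fourier coefficients are $O(\vol(B))$ and their constant terms are $\vol(B)(1+O(x^{-\delta^2}))$. Therefore
$$\frac1{\vol(B)}\sum_{p\leq x}F^\pm(p\alpha)\log p=\sum_{p\leq x}\log p+O\left(x^{1-\delta^2}+\sum_{h\in\ch}\Bigl|\sum_{p\leq x}e(ph\cdot\alpha)\log p\Bigr|\right).$$
Including the higher prime powers changes the last sum by $O(\Delta x^{1/2})$, which is acceptable by (\ref{sizes}).
\end{proof}

Both our Type I and our Type II sums will be bounded in terms of the following quantity.

\begin{defn}
For real $\xi_1,\xi_2$ let
$$Q(\xi_1,\xi_2)=\min_{q\in\N}\bigl(q+x\|q\xi_1\|+x\|q\xi_2\|\bigr),$$
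and put
$$E=\sum_{h_1,h_2\in\ch}\frac1{Q(h_1\cdot\alpha,h_2\cdot\alpha)}.$$
\end{defn}

\section{Frequencies Close to Rationals}

In this section we show that $E$ is small.

\begin{thm}\label{Ebound}
We have $E\ll x^{-\delta^2/5}$.
\end{thm}

For $q\in\N$ and real $t,C\geq1$ define
$$\cw(q,t;C)=\left\{h\in\Z^d:|h|\leq CH,\ \Bigl|h\cdot\alpha-\frac aq\Bigr|\leq\frac tx\text{ for some }a\in\Z\right\}.$$
Here $a$ need not be coprime to $q$.

\subsection{A Single Denominator}

\begin{lem}\label{single}
For fixed $C$ we have
$$\#\cw(q,t;C)\ll_C(qt)^\kappa.$$
Moreover, if $\cw(q,t;C)$ contains a nonzero vector then $qt\gg_CL$.
\end{lem}
\begin{proof}
Write $\cw$ for the set and let $k$ be the dimension of its real span. We may suppose that $k\geq1$. Choose $w_1,\ldots,w_k\in\cw$ spanning a parallelepiped of the largest possible $k$-dimensional volume. By Cramer's rule every $w\in\cw$ has the form $\sum c_iw_i$ with all $|c_i|\leq1$. Let
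$$J=\left\lfloor\frac L{6dC}\right\rfloor\gg_CL$$
and consider the vectors
$$v=w+3\sum_{i=1}^kl_iw_i\qquad(w\in\cw,\ l_i\in\Z,\ 0\leq l_i<J).$$
Comparing coefficients of the $w_i$ shows that these $J^k\#\cw$ vectors are distinct.

Each $v$ is a sum of at most $3dJ$ members of $\cw$. Hence $|v|\leq T/2$, and by (\ref{hyp}) the points $v\cdot\alpha$ are at least $X^{-1}$ apart modulo $1$. On the other hand, by (\ref{sizes}), the distance from $v\cdot\alpha$ to $q^{-1}\Z$ is at most
$$\frac{3dJt}x\leq\frac{Lt}{2x}\leq\frac t{2X}.$$
The points therefore lie in $q$ arcs of length $t/X$, and so
$$J^k\#\cw\leq q(1+t)\leq2qt.$$
This proves the second assertion.

A subspace of dimension $k$ projects injectively onto some set of $k$ coordinates, so we also have $\#\cw\ll_CH^k$. Taking a weighted geometric mean of the two bounds gives
$$\#\cw\ll_C\left(\frac{qt}{L^k}\right)^\kappa H^{k(1-\kappa)}=(qt)^\kappa.$$
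\end{proof}

\subsection{Many Denominators}

Summing Lemma \ref{single} over the denominator would be much too wasteful. The next result shows that most denominators contribute no new vectors.

\begin{thm}\label{many}
Let $r\in\N$ and $t,S\geq1$, with $rt\leq x^{1/2}$. Then
$$\#\bigcup_{s\leq S}\cw(rs,t;1)\ll x^\epsilon(rt)^\kappa S^{2/3}.$$
\end{thm}

Put
$$\rho=rt,\qquad Z=(\Delta\rho^{-\kappa})^{3/2}.$$
If $S\geq Z$ then the trivial bound $O(\Delta)$ is enough. We may therefore assume that $1\leq S<Z$. By (\ref{sizes}) we have $Z\leq x^{3/10}$.

For each integer $j\geq0$ let
$$\cp_j=\left\{(h,\theta)\in\Z^d\times\Q:|h|\leq2^jH,\ |rh\cdot\alpha-\theta|\leq\frac{2^j\rho}x\right\}$$
and
$$G_j(Y)=\sum_{\substack{(h,\theta)\in\cp_j\\ \den\theta\leq Y}}(\den\theta)^{-2/3}.$$
Every $h$ counted in Theorem \ref{many} belongs to a pair in $\cp_0$ with $\den\theta\leq S$. There are thus at most $S^{2/3}G_0(Z)$ such $h$, and it suffices to prove that
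\begin{equation}\label{G0}
G_0(Z)\ll x^\epsilon\rho^\kappa.
\end{equation}
We do this by comparing $G_{j+1}(Z^2)$ with $G_{j+1}(Z)$ and with $G_j(Z)^2$.

\begin{lem}\label{tail}
We have $G_j(Z)\ll_j\Delta$ and
$$G_j(Z^2)=G_j(Z)+O_j(\rho^\kappa).$$
\end{lem}
\begin{proof}
Distinct rationals with denominators at most $2Y$ differ by at least $(2Y)^{-2}$. Each $h$ therefore occurs in $O_j(1+Y^2\rho/x)$ pairs with $Y\leq\den\theta<2Y$. The total weight of the pairs in this range is
$$\ll_j\Delta Y^{-2/3}+\frac{\Delta Y^{4/3}\rho}x.$$
Now $\Delta Z^{-2/3}=\rho^\kappa$, and by (\ref{sizes})
$$\frac{\Delta Z^{8/3}\rho}x=\frac{\Delta^5\rho^{1-4\kappa}}x\leq1.$$
The two assertions follow by summing over dyadic values of $Y$ in $[1,Z]$ and in $[Z,Z^2]$ respectively.
\end{proof}

\begin{lem}\label{square}
We have
$$G_j(Z)^2\ll_jx^\epsilon\rho^\kappa G_{j+1}(Z^2).$$
\end{lem}
\begin{proof}
The left side is a sum of $(s_1s_2)^{-2/3}$ over pairs $(h_1,\theta_1),(h_2,\theta_2)\in\cp_j$, where $\theta_i=a_i/s_i$ in lowest terms and $s_i\leq Z$. We group the terms according to
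$$(h,\theta)=(h_1+h_2,\theta_1+\theta_2).$$
This lies in $\cp_{j+1}$, and $s=\den\theta$ is at most $Z^2$.

Let $g=(s_1,s_2)$ and $s_i=gk_i$, so that
$$\theta=\frac{a_1k_2+a_2k_1}{gk_1k_2}.$$
The numerator is coprime to $k_1k_2$. Its highest common factor $u$ with the denominator therefore divides $g$. Writing $g=fu$, we have
$$s=k_1k_2f,\qquad s_1s_2=sfu^2.$$

Fix $(h,\theta)$ and $k_1,k_2,f,u$. These determine $s_1$, $s_2$ and $g$. Suppose that $(h_i,\theta_i)$ and $(h_i',\theta_i')$ give two decompositions of $(h,\theta)$ with these parameters. Then
$$\theta_1-\theta_1'=\theta_2'-\theta_2\in s_1^{-1}\Z\cap s_2^{-1}\Z=g^{-1}\Z.$$
Since
$$\left|(h_1-h_1')\cdot\alpha-\frac{\theta_1-\theta_1'}r\right|\leq\frac{2^{j+1}t}x,$$
we deduce that
$$h_1-h_1'\in\cw(rg,2^{j+1}t;2^{j+1}).$$
By Lemma \ref{single} there are $O_j((g\rho)^\kappa)$ possibilities for $h_1$. Once $h_1$ is given, $\theta_1$ lies in a fixed coset of $g^{-1}\Z$ and in an interval of length $2^{j+1}\rho/x$. As $g\rho\leq Zx^{1/2}\leq x$, there are $O_j(1)$ possibilities for $\theta_1$. The pair $(h_2,\theta_2)$ is then determined.

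We have shown that
$$G_j(Z)^2\ll_j\sum_{\substack{(h,\theta)\in\cp_{j+1}\\ s=\den\theta\leq Z^2}}\ \sum_{k_1k_2f=s}\ \sum_{u=1}^\infty\frac{(fu\rho)^\kappa}{(sfu^2)^{2/3}}.$$
Because $\kappa<\frac13$, the series $\sum u^{\kappa-4/3}$ converges and $f^{\kappa-2/3}\leq1$. The two inner sums are therefore $O(x^\epsilon\rho^\kappa s^{-2/3})$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{many}]
Let $\gamma_j=1+\rho^{-\kappa}G_j(Z)$. Lemmas \ref{tail} and \ref{square} give
$$\gamma_j\ll_jx\qquad\text{and}\qquad\gamma_j^2\ll_jx^\epsilon\gamma_{j+1}.$$
Let $l$ be the least positive integer with $2^{-l}\leq\epsilon$. Applying the second inequality $l$ times, and then the first, we find that
$$\gamma_0\ll x^{\epsilon/2+\epsilon/4+\cdots+\epsilon/2^l}\gamma_l^{1/2^l}\ll x^{2\epsilon}.$$
Since $\epsilon$ is arbitrary, this gives (\ref{G0}).
\end{proof}

\subsection{Completing the Proof of Theorem \ref{Ebound}}

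By (\ref{sizes}), the terms of $E$ with $Q(h_1\cdot\alpha,h_2\cdot\alpha)>x^{2/5}$ contribute
$$\ll\Delta^2x^{-2/5}\leq x^{-2\delta/3}.$$
Let $E_1$ be the sum of the other terms.

For $t=1,2,4,\ldots$ let $\cR_t$ be the set of $(h,q)\in\ch\times\N$ such that $qt\leq2x^{2/5}$ and
$$\left|h\cdot\alpha-\frac aq\right|\leq\frac tx\quad\text{for some $a$ with }(a,q)=1.$$
Two distinct fractions with denominators at most $2x^{2/5}/t$ differ by at least $t^2/(4x^{4/5})$, which exceeds $2t/x$. Hence each $h$ occurs at most once in $\cR_t$. If $r\mid q$ for some $(h,q)\in\cR_t$ then $rt\leq x^{1/2}$. We may therefore split $q/r$ into dyadic ranges and apply Theorem \ref{many} to get
\begin{equation}\label{Rt}
\sum_{\substack{(h,q)\in\cR_t\\ r\mid q}}\left(\frac rq\right)^{2/3}\ll x^\epsilon(rt)^\kappa
\end{equation}
for every $r\in\N$.

Consider a term of $E_1$. Write $Q=Q(h_1\cdot\alpha,h_2\cdot\alpha)$ and let $q$ attain the minimum defining it. Let $t$ be the power of $2$ with $Q/q\leq t<2Q/q$. Take a multiple of $1/q$ nearest to $h_i\cdot\alpha$ and write it in lowest terms as $a_i/q_i$. Then
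$$\left|h_i\cdot\alpha-\frac{a_i}{q_i}\right|=\frac{\|qh_i\cdot\alpha\|}q\leq\frac tx\qquad\text{and}\qquad\frac{q_1q_2t}{(q_1,q_2)}\leq qt<2Q.$$
In particular $(h_i,q_i)\in\cR_t$ for $i=1,2$. Putting $r=(q_1,q_2)$ and using (\ref{Rt}), we obtain
\begin{align*}
E_1&\ll\sum_t\ \sum_{(h_1,q_1)\in\cR_t}\frac1{q_1t}\sum_{r\mid q_1}\ \sum_{\substack{(h_2,q_2)\in\cR_t\\ r\mid q_2}}\frac r{q_2}\\
&\ll x^\epsilon\sum_t\ \sum_{(h_1,q_1)\in\cR_t}(q_1t)^{\kappa-1}.
\end{align*}
Since $h_1\neq0$, Lemma \ref{single} shows that $q_1t\gg L$. A second application of (\ref{Rt}), now with $r=1$, gives
$$E_1\ll x^\epsilon L^{\kappa-\frac13}\sum_tt^{-2/3}\sum_{(h_1,q_1)\in\cR_t}q_1^{-2/3}\ll x^{2\epsilon}L^{\kappa-\frac13}\sum_tt^{\kappa-\frac23}.$$
The last sum runs over powers of $2$ and so is bounded. Finally $L\geq x^{\delta(2+\delta)}$ and
$$\delta(2+\delta)\left(\frac13-\kappa\right)=\frac{\delta^2(2+\delta)}{3(3+\delta)}\geq\frac{2\delta^2}9.$$
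As $\frac29>\frac15$, a small choice of $\epsilon$ completes the proof of Theorem \ref{Ebound}.

\section{Type I Sums}

Only the diagonal terms of $E$ are needed here.

\begin{thm}\label{typei}
We have
$$\sum_{h\in\ch}\ \sum_{m\leq x^{4/5}}\ \max_{y\leq x/m}\left|\sum_{n\leq y}e(mnh\cdot\alpha)\right|\ll x^{1-\delta^2/5}\log x.$$
\end{thm}
\begin{proof}
Fix $h$ and write $\xi=h\cdot\alpha$ and $Q=Q(\xi,\xi)$. Taking $q=1$ in the definition shows that $Q\leq1+x$, so $4x/Q\geq1$. By Dirichlet's theorem there are coprime $a,q$ with
$$1\leq q\leq\frac{4x}Q,\qquad|q\xi-a|\leq\frac Q{4x}.$$
Then $Q\leq q+2x\|q\xi\|\leq q+Q/2$, whence $q\geq Q/2$. We also have $|\xi-a/q|\leq q^{-2}$. Summing the geometric series over $n$ and applying (\ref{minsum}), we see that this $h$ contributes
$$\ll\left(\frac xq+x^{4/5}+q\right)\log x\ll\left(\frac xQ+x^{4/5}\right)\log x.$$
The whole sum is therefore $O((xE+\Delta x^{4/5})\log x)$. Theorem \ref{Ebound} and (\ref{sizes}) now give the stated bound.
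\end{proof}

\section{Type II Sums}

Our bilinear estimate is as follows.

\begin{thm}\label{typeii}
Suppose that $M,N\geq x^{2/5}$ and $MN\leq x$. For any complex numbers $u_m,v_n$ of modulus at most $1$,
$$\sum_{h\in\ch}\Biggl|\sum_{\substack{m\sim M,\ n\sim N\\ mn\leq x}}u_mv_ne(mnh\cdot\alpha)\Biggr|\ll x^{1-\delta^2/10}\log x.$$
\end{thm}

We will apply Cauchy's inequality with the sum over $h$ inside the square. This leads to a lattice point problem for each pair of frequencies, which we treat first.

\begin{lem}\label{lattice}
If $M,N\geq1$ and $MN\leq x$ then, for all real $\xi_1,\xi_2$,
$$\sum_{|n_1|,|n_2|\leq2N}\min\left(M,\frac1{\|n_1\xi_1+n_2\xi_2\|}\right)\ll\left(MN+N^2+\frac{xN}{Q(\xi_1,\xi_2)}\right)\log x.$$
\end{lem}
\begin{proof}
Write $Q=Q(\xi_1,\xi_2)$. For $1\leq Y\leq M$ let $K(Y)$ be the set of $(y_1,y_2,y_3)\in\R^3$ with
$$|y_1|,|y_2|\leq2N,\qquad|y_1\xi_1+y_2\xi_2-y_3|\leq Y^{-1}.$$
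Its volume is $32N^2/Y$. A nonzero integer point has either $(y_1,y_2)\neq0$, or $y_1=y_2=0$ and $|y_3|\geq1$. Hence $\lambda_1\geq(2N)^{-1}$.

The maximum of $a_1y_1+a_2y_2-qy_3$ on $K(Y)$ is
$$2N|a_1-q\xi_1|+2N|a_2-q\xi_2|+\frac{|q|}Y,$$
and $\lambda_1^*$ is the least value of this expression for nonzero $(a_1,a_2,q)\in\Z^3$. When $q=0$ the expression is at least $2N$. When $q\neq0$ it is at least $NQ/x$, because $Y^{-1}\geq N/x$. It follows from (\ref{geom}) that
$$\lambda_3\ll\frac1N+\frac x{NQ},$$
and then that
$$\#(K(Y)\cap\Z^3)\ll1+\frac1{\lambda_1}+\frac{1+\lambda_3}{\lambda_1\lambda_2\lambda_3}\ll N+\frac{N^2}Y+\frac{xN}{YQ}.$$

Every term of the sum in the lemma lies in $[Y,2Y)$ for some power of two $Y\in[1,M]$. The corresponding pair $(n_1,n_2)$ then extends to an integer point of $K(Y)$. We multiply the last bound by $2Y$ and sum over these $Y$ to finish the proof.
\end{proof}

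\begin{proof}[Proof of Theorem \ref{typeii}]
Call the sum $\Sigma$. For suitable $c_h$ of modulus $1$ we have
$$\Sigma=\sum_{m\sim M}u_m\sum_{h\in\ch}\ \sum_{\substack{n\sim N\\ n\leq x/m}}c_hv_ne(mnh\cdot\alpha).$$
Apply Cauchy's inequality in $m$ and expand the square. For fixed $h_1,h_2,n_1,n_2$ the variable $m$ runs over an interval, so
$$\Sigma^2\ll M\sum_{h_1,h_2\in\ch}\ \sum_{n_1,n_2\sim N}\min\left(M,\frac1{\|n_1h_1\cdot\alpha-n_2h_2\cdot\alpha\|}\right).$$
By Lemma \ref{lattice} and the assumptions on $M$ and $N$,
\begin{align*}
\Sigma^2&\ll\bigl(\Delta^2(M^2N+MN^2)+xMNE\bigr)\log x\\
&\ll x^2\bigl(\Delta^2x^{-2/5}+E\bigr)\log x.
\end{align*}
This is $O(x^{2-\delta^2/5}\log x)$ by (\ref{sizes}) and Theorem \ref{Ebound}.
\end{proof}

\section{Proof of the Theorems}

\subsection{Proof of Theorem \ref{mainthm}}\label{proofmain}

By Lemma \ref{reduction} we need only prove Theorem \ref{expsum}. Let $U=x^{2/5}$ and $f(n)=e(nh\cdot\alpha)$. Vaughan's identity, \cite[Chapter 24]{davenport}, gives
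\begin{align*}
\sum_{n\leq x}\Lambda(n)f(n)={}&\sum_{n\leq U}\Lambda(n)f(n)+\sum_{m\leq U}\mu(m)\sum_{n\leq x/m}f(mn)\log n\\
&-\sum_{m\leq U^2}a_m\sum_{n\leq x/m}f(mn)-\sum_{\substack{m,n>U\\ mn\leq x}}\Lambda(m)b_nf(mn),
\end{align*}
where $|a_m|\leq\log m$ and $b_n\ll n^\epsilon$. These coefficients do not depend on $h$.

We take absolute values and sum over $h\in\ch$. The first sum contributes $O(\Delta U)=O(x^{3/5})$. After removing $\log n$ by partial summation, Theorem \ref{typei} bounds the contribution of the second and third by $O(x^{1-\delta^2/5}\log^2x)$. The fourth splits into $O(\log^2x)$ dyadic pieces with $M,N\geq U$ and $MN\leq x$. By Theorem \ref{typeii} they contribute $O(x^{1-\delta^2/10+\epsilon})$. This proves Theorem \ref{expsum}, and with it Theorem \ref{mainthm}.

\subsection{Proof of Theorems \ref{algebraic} and \ref{general}}

Let $w>d$ and $0<\tau<\frac1{5w}$, and put
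$$\sigma=\frac{\frac35-\delta}{(3+\delta)w}.$$
This tends to $\frac1{5w}$ as $\delta\to0$. We may therefore fix $\delta\in(0,\frac1{10})$ so that $\sigma\geq\delta$ and $(1-\delta)\sigma\geq\tau$. Suppose that $T$ is a large number for which
\begin{equation}\label{scale}
\|h\cdot\alpha\|\geq T^{-w}\quad\text{for all }h\in\Z^d\text{ with }0<|h|\leq T.
\end{equation}
Define $x$ and $H$ by $x^{3/5-\delta}=T^w$ and $H^{3+\delta}=T$. Then (\ref{hyp}) holds, $H=x^\sigma\geq x^\delta$, and $H^{-1+\delta}\leq x^{-\tau}$. Theorem \ref{mainthm} and the Prime Number Theorem show that
\begin{equation}\label{asymp}
\sum_{\substack{p\leq x\\ p\alpha\in B}}\log p=(1+o(1))\vol(B)x
\end{equation}
as $T\to\infty$ through such values, uniformly for boxes with all sides at least $x^{-\tau}$. Take $B$ to be the cube of side $x^{-\tau}$ centred at $\beta$. We obtain $\gg x^{1-d\tau}/\log x$ primes $p\leq x$ with
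$$\|p\alpha-\beta\|\leq x^{-\tau}\leq p^{-\tau}.$$
Since $d\tau<\frac15$, their number tends to infinity with $T$.

For Theorem \ref{general} we may assume that $\tau>0$, and we choose $w>\hat\omega(\alpha)$ with $\tau<\frac1{5w}$. By the definition of $\hat\omega(\alpha)$ there are arbitrarily large $T$ satisfying (\ref{scale}). Hence (\ref{ineq}) has infinitely many prime solutions.

Under the hypotheses of Theorem \ref{algebraic}, Schmidt's theorem, \cite{schmidt}, states that
$$\|h\cdot\alpha\|\gg_{\alpha,\epsilon}|h|^{-d-\epsilon}$$
for all nonzero $h\in\Z^d$. Choose $w>d$ with $\tau<\frac1{5w}$. Then (\ref{scale}) holds for every large $T$, so (\ref{asymp}) holds as $x\to\infty$ without restriction. This proves Theorem \ref{algebraic}.

\subsection{Proof of Theorem \ref{compatible}}

The numbers $\alpha_1,\ldots,\alpha_s$ generate a subgroup of $\R/\Z$ of rank $d$. Compatibility says that this group has no torsion, so it is free. Choose a basis, represented by integer linear combinations $\phi_1,\ldots,\phi_d$ of the $\alpha_j$. The $\phi_i$ are algebraic, and $1,\phi_1,\ldots,\phi_d$ are linearly independent over $\Q$. Each $\alpha_j$ is congruent modulo $1$ to an integer linear combination of the $\phi_i$, so that
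$$\max_{j\leq s}\|p\alpha_j\|\ll_\alpha\max_{i\leq d}\|p\phi_i\|.$$
Now apply Theorem \ref{algebraic} to $(\phi_1,\ldots,\phi_d)$, with $\beta=0$ and a positive exponent $\tau'\in(\tau,\frac1{5d})$. For large $p$ the factor $p^{\tau'-\tau}$ exceeds the implied constant, and Theorem \ref{compatible} follows.

\end{document}
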